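\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\kb}{\overline k}
\newcommand{\sS}{\mathscr S}
\newcommand{\sC}{\mathscr C}
\newcommand{\sH}{\mathscr H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fo}{\mathfrak o}
\newcommand{\Isog}{p\text{-}\mathrm{Isog}}
\newcommand{\Hred}{H^{\mathrm{red}}}
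\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\DeclareMathOperator{\lat}{lat}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ret}{ret}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Fil}{Fil}

\title{Congruence relations of Shimura varieties with hyperspecial level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Chai--Faltings congruence relation holds, as an identity of cycles, on the integral canonical models of Shimura varieties with hyperspecial level. This covers abelian type at all unramified primes, and arbitrary type at all large primes. The Hecke polynomial can be replaced by its radical. For Hodge type and odd $p$, the radical is the minimal polynomial of the Frobenius cycle.
\end{abstract}
\maketitle

\section{Introduction}

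Fix a Shimura datum $(G,\mathsf X)$ with reflex field $E$, a prime $p$ at which $G$ has a reductive model, and a neat level $K=K_pK^p$ with $K_p=G(\Z_p)$. Let $v$ be a place of $E$ over $p$, with residue field $k$. The cohomology of the Shimura variety $Sh=Sh_K$ carries commuting actions of the Galois group of $E$ and of the spherical Hecke algebra $\sH=\sH(G(\Q_p)/\!/K_p,\Q)$. Blasius and Rogawski \cite{BR} defined a polynomial $H(X)\in\sH[X]$ which should tie the two actions together.

\begin{conjecture}\label{BRconj}
On the $\ell$-adic intersection cohomology of the Baily--Borel compactification of $Sh$, the geometric Frobenius at $v$ is a root of $H$.
\end{conjecture}

The classical relation of Eichler and Shimura is finer, since it is an equality of cycles in characteristic $p$. For a datum of Hodge type, Hecke correspondences specialize to cycles on the space $\Isog_k$ of $p$-isogenies, and the Frobenius isogenies form a further cycle $F$. The following statement goes back to Chai and Faltings \cite{FC}; see \cite{M,K,Li}.

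\begin{conjecture}\label{CFconj}
If $(G,\mathsf X)$ is of Hodge type, then $H(F)=0$ in the algebra of cycles $\Q[\Isog_k]$.
\end{conjecture}

The first cases of Conjecture \ref{CFconj} were those in which the $\mu$-ordinary locus sees all the relevant cycles \cite{FC,W,B,M,BW}. Koskivirta \cite{K} dealt with basic cycles for unitary groups of signature $(n-1,1)$, and H.~Li \cite{Li} proved the conjecture for $\mathrm{GSpin}(n,2)$. The most general result I know is due to S.~Y.~Lee \cite{Lee}. For $p>2$ it covers Hilbert modular varieties at inert primes, and those data of Hodge type whose unramified Newton classes satisfy a Hodge--Newton decomposability condition.

More is known on cohomology. Wu \cite{Wu} proved Conjecture \ref{BRconj} for Hodge type, following Xiao--Zhu \cite{XZ}. Daniels, van Hoften, Kim and Zhang \cite{DHKZ} treated usual and compactly supported cohomology for abelian type, even at Iwahori level. See also \cite{CHZ}.

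This paper proves Conjecture \ref{CFconj} in full, with a smaller polynomial, and extends it beyond abelian type. Let $\Hred$ be the product of the distinct monic irreducible factors of $H$. Integral canonical models are understood in the sense of Madapusi and Youcis \cite{MY}, recalled in \S\ref{models}, and are taken to be schemes.

\begin{theorem}\label{main}
Let $\sS$ be an integral canonical model of $Sh$ at $v$. Then $\Hred(F)=0$ as a cycle on $\sS_k\times\sS_k$, where $F$ is the graph of Frobenius. If $(G,\mathsf X)$ is of Hodge type, then $\Hred(F)=0$ in $\Q[\Isog_k]$. In particular Conjecture \ref{CFconj} is true.
\end{theorem}

By \cite[\S1.1]{MY}, which builds on \cite{Ki,IKY,BST}, such a model exists in the following cases:
\begin{itemize}
\item abelian type, any $p$, and $K^p$ small;
\item pre-abelian type, $p>2$, and $K^p$ small;
\item any given Shimura variety, and all sufficiently large $p$.
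\end{itemize}

The radical can be much smaller than $H$. For a Hilbert modular variety of dimension $g$ at an inert prime, $H$ has degree $2^g$ and $\Hred$ has degree $g^2-g+2$. No further reduction is possible.

\begin{theorem}\label{sharp}
Suppose that $(G,\mathsf X)$ is of Hodge type and $p>2$. The kernel of the map $\sH[X]\to\Q[\Isog_k]$, $X\mapsto F$, is generated by $\Hred$.
\end{theorem}

\begin{corollary}\label{coh}
Let $Sh_K$ be any Shimura variety of neat level. For all but finitely many $p$, all $v\mid p$ and all $\ell\neq p$, the geometric Frobenius at $v$ is a root of $\Hred$ on $H^\bullet_c(Sh_{\overline E},\Q_\ell)$ and on $H^\bullet(Sh_{\overline E},\Q_\ell)$. In particular, Conjecture \ref{BRconj} holds at almost all places for every compact Shimura variety.
\end{corollary}

I do not treat the intersection cohomology of noncompact varieties. Lee and Madapusi have announced Rapoport--Zink uniformization, CM lifts and Igusa stacks for general canonical models; see \cite[\S1.1]{MY}. Those results are not used here, and the proof of Theorem \ref{main} needs no uniformization.

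As in \cite{K,Li,Lee}, the polynomial has one factor for each Newton stratum, and the task is to show that this factor kills the cycles lying over that stratum. Lee's argument requires certain intersection numbers on the special fiber to be nonzero, and this is the source of her hypothesis. I pair the cycles with analytic cycles in the generic fiber instead, along which the $p$-adic Galois representation is triangular. Hecke operators act on these through the Satake transform, much as in B\"ultel's group theoretic relation \cite{B}; compare also \cite{Bou}. The main point is that the pairing is nondegenerate. This comes from an extremal argument in a building, based on the theorem of Xiao and Zhu \cite{XZ} on stabilizers of components of affine Deligne--Lusztig varieties. Frobenius is computed by a closing lemma, which reduces its action to the reciprocity law at special points.

Section \ref{poly} factors the polynomial, and Section \ref{statement} sets up the algebras of cycles. Section \ref{framed} bounds dimensions and states the relation on one stratum. Section \ref{toral} studies the points whose crystal comes from a torus. Section \ref{stratum} proves the relation on one stratum, and Section \ref{end} deduces the results above.

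\section{The Hecke polynomial and its radical}\label{poly}

\subsection{The Satake transform}
Write $q=|k|=p^n$, $W=W(\kb)$ and $L=W[1/p]$, and let $\sigma$ be the Frobenius of $L$. Choose opposite Borel subgroups $B=TN$ and $B^-=TN^-$ of $G$ over $\Z_p$. Let $\Omega$ be the absolute Weyl group and $\rho$ the half sum of the positive roots. Put $\Lambda=X_*(T)^\sigma=T(\Q_p)/T(\Z_p)$ and $p^\lambda=\lambda(p)$.

In the proofs, coefficients are extended from $\Q$ to $\Ql$, with a fixed $\sqrt p$. The Satake transform
\begin{equation}\label{satake}
\mathcal S(f)=\sum_{\lambda\in\Lambda}p^{-\langle\rho,\lambda\rangle}\Bigl(\sum_{g\in N(\Q_p)p^\lambda K_p/K_p}f(g)\Bigr)e^\lambda
\end{equation}
then identifies $\sH$ with the $\Omega^\sigma$-invariants of $\Ql[\Lambda]$.

Let $\mu$ be the dominant conjugate of the \emph{inverse} of the Hodge cocharacter, so that $d=\dim Sh=\langle2\rho,\mu\rangle$. A function $f\in\sH$ will send a point $y$ to $\sum_{g\in G(\Q_p)/K_p}f(g)\,yg$. Papers which index an isogeny by the inverse double coset, such as \cite{Li}, use the inverse cocharacter. The two changes cancel.

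\subsection{The factors}
The Hecke polynomial is $H(X)=\det(X-q^{d/2}r_\mu((\hat g\rtimes\sigma)^n))$, where $r_\mu$ has highest weight $\mu$ and $\sigma^n$ fixes its highest weight vector. For an orbit $\fo$ of $\sigma^n$ in $\Omega\mu$, of length $m$, and any $\mu'\in\fo$, put
\[
\lambda_\fo=\sum_{i=0}^{nm-1}\sigma^i\mu'\in\Lambda,\qquad P_\fo(X)=X^m-q^{md/2}e^{\lambda_\fo}.
\]
By \cite[(2.7)]{W} (see also \cite[\S2.3]{Lee}), one has $\mathcal S(H)=\prod_\fo P_\fo$.

The $\sigma$-conjugacy class $b(\fo)$ of $p^{\mu'}$ lies in the Kottwitz set $B(G,\mu)$. For $b\in B(G,\mu)$ define a monic polynomial $H_b$ by
\[
\mathcal S(H_b)=\operatorname{lcm}\{P_\fo: b(\fo)=b\},
\]
with $H_b=1$ if the set is empty. The right side is $\Omega^\sigma$-invariant, so $H_b$ has coefficients in $\sH$.

Each $P_\fo$ is separable. A sufficiently divisible power of one of its roots determines the $\sigma$-average of $\mu'$, and hence $b(\fo)$. So the $H_b$ are separable and pairwise coprime, and
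\begin{equation}\label{factor}
\Hred=\prod_{b\in B(G,\mu)}H_b .
\end{equation}

In the Hilbert example of the introduction, $\Omega\mu$ is the set of subsets of $\Z/g$, and $b(\fo)$ records the size $j$ of the subset. The factor $H_b$ has degree $1$ for $j=0,g$, and degree $g$ otherwise.

\section{Statement of the congruence relation}\label{statement}

\subsection{Integral models}\label{models}
Let $G^c$ be the cuspidal quotient of $G$. It is a quotient by a central torus, and $G^c=G$ for Hodge type. The tower at $p$ gives a $G^c(\Z_p)$-torsor $Sh_\infty\to Sh$, and $G(\Q_p)$ acts on $Sh_\infty$ on the right. All crystals below have structure group $G^c$. In statements about them, $G$, $B$ and $T$ stand for their images in $G^c$.

An \emph{aperture} is a torsor on the syntomification with a prescribed Hodge type. Gardner and Madapusi \cite[\S1.2]{GM} show that apertures form a formally smooth stack, governed by Grothendieck--Messing theory. This holds for any smooth affine group with a $1$-bounded cocharacter, so for $T$, $B$ and $B^-$ as well as $G$. Over a perfect ring, a $(G,\mu)$-aperture is the same as an $F$-crystal with $G$-structure of type $\mu$.

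\begin{definition}[\cite{MY}]
A separated model $\sS$ of $Sh$, of finite type over $O_{E,(v)}$, is an \emph{integral canonical model} if the following hold.
\begin{enumerate}
\item Its completion has a formally \'etale map to the stack of $(G^c,\mu)$-apertures, with \'etale realization $Sh_\infty$.
\item A point of $Sh$ over a complete discretely valued extension of $E_v$ with perfect residue field is integral if and only if its Galois representation is crystalline, if and only if it is potentially crystalline.
\end{enumerate}
\end{definition}

Such a model is smooth. The aperture gives an $F$-crystal with $G$-structure on $\sS_k$, with a Hodge filtration whose Kodaira--Spencer map is an isomorphism. Let $\cE$ be the associated convergent $F$-isocrystal, with Frobenius $\varphi$. The local systems attached to $Sh_\infty$ are crystalline and associated with the filtered isocrystal $\cE$ \cite{GR,IKY}.

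A \emph{classical point} is a point over a finite extension of $L$. If such a point has reduction $x$, then $\cE_x$ is $D_{\mathrm{cris}}$ of its Galois representation. For Hodge type, $\cE$ is the isocrystal of the universal abelian scheme with its tensors.

\subsection{Hecke correspondences}
An \emph{isogeny correspondence} is a $k$-scheme $D$ with proper maps $s,t:D\to\sS_k$ and an isomorphism $\theta:s^*\cE\simeq t^*\cE$. These compose by fiber product. One example is the graph of the $q$-Frobenius, with $\theta=\varphi^{-n}$.

For $g\in G(\Q_p)$, map $Sh_{K\cap gKg^{-1}}$ to $Sh\times Sh$ by $y\mapsto(y,yg)$. Let $\sC_g$ be the normalization of $\sS\times\sS$ in this variety, with projections $s$ and $t$.

\begin{lemma}\label{theta}
The special fiber of $\sC_g$ is an isogeny correspondence. At the reduction of a classical point, $\theta$ is $D_{\mathrm{cris}}$ of the isomorphism of rational Galois representations given by $g$.
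\end{lemma}

\begin{proof}
Choose a compactification of $s$ in which $\sC_g$ is schematically dense. It is flat over $O_{E,(v)}$, and its boundary lies in the special fiber. A closed boundary point would be the reduction of a classical point $y$ with $s(y)$ integral. Then $t(y)$ is crystalline, hence integral. Since $\sC_g$ is finite over $\sS\times\sS$, the point $y$ extends to $\sC_g$, a contradiction. So $s$ is proper, and so is $t$ by symmetry.

On the generic fiber of the completion of $\sC_g$, the element $g$ identifies the two pullbacks of the $\Q_p$-local systems. This gives a horizontal isomorphism $\theta$ between the bundles attached to $s^*\cE$ and $t^*\cE$. The tube of a closed point of the normal scheme $\sC_g\otimes W$ is connected \cite[Theorem 7.4.1]{dJ}, and on it both connections are trivialized by fibers of $\cE$. Hence the isomorphism on $D_{\mathrm{cris}}$ at a classical point depends only on the reduction of that point.

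Now embed $\sC_g$ locally in a smooth scheme $P$. The tube of $\sC_{g,k}$ in $\sC_g\times P$ maps smoothly to its tube in $P$. This map is surjective because $\sC_g$ is flat. The pullback of $\theta$ to the first tube descends to the second: the descent condition can be tested at classical points, where it has just been proved. The result is horizontal and commutes with Frobenius, as one sees on the tubes of closed points.
\end{proof}

\subsection{The algebras of cycles}\label{algebras}
By Proposition \ref{dim} below, the image of an isogeny correspondence in $\sS_k\times\sS_k$ has dimension at most $d$. Consider the $d$-cycles supported on such images. They are composed by refined intersection over the smooth scheme $\sS_k$, followed by proper pushforward. The result lies in $CH_d$ of a scheme of dimension at most $d$, so it is a well defined cycle. This gives an algebra.

Send $1_{K_pgK_p}$ to the pushforward of $[\sC_{g,k}]$, which is the specialization of the Hecke correspondence. Specialization commutes with refined intersection and pushforward \cite[\S20.3]{Fu}, so this defines a homomorphism from $\sH$.

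The graph $F$ of Frobenius is central. Indeed, the two products of $F$ with a $d$-cycle $\Gamma$ over $k$ both become $q^d\Gamma$ after pushforward by Frobenius on the source, and that pushforward is injective.

For Hodge type, $\Isog$ classifies pairs of points of $\sS$ together with a $p$-power quasi-isogeny respecting the tensors and the level structure \cite[\S3]{Li}. Its connected components are finite and unramified over $\sS\times\sS$, and their special fibers are isogeny correspondences. The normal scheme $\sC_g$ maps to $\Isog$, compatibly with $\theta$. The same construction gives the algebra $\Q[\Isog_k]$ of $d$-cycles, the map from $\sH$, and the central element $F$. Theorem \ref{main} refers to these two algebras.

\section{Isocrystals and framed varieties}\label{framed}

From now on special fibers are taken over $\kb$. Fix $b\in G(L)$ with class in $B(G,\mu)$ and dominant Newton point $\nu_b$. Let $\sS^b$ be the Newton stratum, and put
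\[
r=\langle\rho,\mu-\nu_b\rangle,\qquad J=\{j\in G(L):j^{-1}b\sigma(j)=b\}.
\]
Consider the affine Deligne--Lusztig variety
\[
X_b=\{g\in G(L)/G(W): g^{-1}b\sigma(g)\in G(W)p^{\sigma\mu}G(W)\}.
\]
By \cite[Theorem 3.1]{Zhu} it has dimension $r-\frac12\mathrm{def}(b)$. The defect vanishes exactly when $b$ is \emph{unramified}, that is, $\sigma$-conjugate to some $p^\eta$ with $\eta\in X_*(T)$ \cite[\S4.2]{XZ}.

\subsection{Framed varieties}
A \emph{framing} of a $\kb$-scheme $A\to\sS$ is an isomorphism of $\cE|_A$ with the constant convergent $F$-isocrystal defined by $b$. The group $J$ acts on framings. A \emph{framed variety} is a reduced proper $\kb$-scheme, unramified over $\sS$, with a framing such that distinct closed points give distinct framed points of $\sS$. Framed varieties take the place of closed subvarieties of a Rapoport--Zink space.

\begin{lemma}\label{image}
Let $A\to\sS$ be a reduced proper $\kb$-scheme with a framing. Then $A$ maps onto a unique framed variety $A'$ having the same framed points.
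\end{lemma}

\begin{proof}
The locus in $A\times_\sS A$ where the two framings agree is open and closed. By Stein factorization, \'etale locally around $x\in\sS(\kb)$ we can write $A=\bigsqcup A_i$, with one piece for each framed point over $x$. After shrinking, the locus of agreement is $\bigsqcup A_i\times_\sS A_i$.

Take the disjoint union of the reduced images of the $A_i$. A framed variety must have this local form, so these schemes glue to a unique $A'$. The framing descends to $A'$ by proper descent for convergent isocrystals \cite[Theorem 4.6]{Og}.
\end{proof}

In particular any two framed varieties lie in a third. On a framed variety $A$, the crystal is a family of lattices in a constant isocrystal. It defines a map
\[
\lat:A^{\mathrm{perf}}\longrightarrow X_b .
\]
This map has finite fibers. Indeed, on a smooth curve contained in a fiber the crystal is constant, so its Hodge filtration is horizontal. The curve is unramified over $\sS$, so this contradicts the Kodaira--Spencer isomorphism. Thus
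\begin{equation}\label{fiberdim}
\dim A\le r-\tfrac12\mathrm{def}(b).
\end{equation}

\subsection{Dimension bounds}
For Hodge type the next lemma follows from Hamacher's dimension formula \cite{Ha}.

\begin{lemma}\label{newton}
$\dim\sS^b\le d-r$.
\end{lemma}

\begin{proof}
Let $Z$ be a smooth dense open subset of a component of $\sS^b$. We shrink it freely. The slope filtration \cite{Ka} is a horizontal reduction of $\cE|_Z$ to a parabolic subgroup $P=MU$, where $M$ is the centralizer of $\nu_b$. Since $G/P$ is proper, we may assume that it is a reduction of the crystal. We may also assume that the Hodge filtration stays in a single $P$-orbit, that of an $M$-dominant $\mu'\in\Omega\mu$.

The induced $M$-crystal has type $\mu'$ and is basic. Its isocrystal therefore becomes constant on a pro-\'etale cover. So, \'etale locally, $Z^{\mathrm{perf}}$ maps to a basic affine Deligne--Lusztig variety for $M$, which has dimension at most $\langle\rho_M,\mu'\rangle$.

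On a smooth subvariety of a fiber of this map, the $M$-crystal is pro-\'etale locally constant, so its Kodaira--Spencer map vanishes. The tangent spaces of that subvariety thus embed in $\operatorname{Lie}U/\Fil^0$. There are $d-\langle2\rho_M,\mu'\rangle$ roots of $U$ pairing to $\pm1$ with $\mu'$, and the sum of these pairings is $\pm\langle2\rho,\nu_b\rangle$. Hence $\operatorname{Lie}U/\Fil^0$ has rank at most $d/2-\langle\rho_M,\mu'\rangle+\langle\rho,\nu_b\rangle$. Adding the two bounds gives $\dim Z\le d/2+\langle\rho,\nu_b\rangle=d-r$.
\end{proof}

\begin{proposition}\label{dim}
The image of an isogeny correspondence in $\sS_k\times\sS_k$ has dimension at most $d$. If a $d$-dimensional component lies generically over $\sS^b$, then $b$ is unramified, and the component dominates a $(d-r)$-dimensional component of $\sS^b$ under $s$. For Hodge type, the same holds for $\Isog_k$.
\end{proposition}

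\begin{proof}
A framing of $x\in\sS^b(\kb)$ gives, through $\theta$, a framing of $t:s^{-1}(x)\to\sS$. Apply Lemma \ref{image}, the bound \eqref{fiberdim}, and Lemma \ref{newton}.
\end{proof}

\subsection{Framed cycles}\label{action}
Suppose that $b$ is unramified. A \emph{framed cycle} is a finite linear combination of irreducible framed varieties of dimension $r$.

Let $D$ be an isogeny correspondence with a $d$-cycle $\Gamma$ on it, and let $A$ be a framed variety. The map $t:A\times_{\sS,s}D\to\sS$ has a framing, so it defines a framed variety $A'$. For an $r$-cycle $Z$ on $A$, push the refined product $Z\times_\sS\Gamma$ forward to $A'$. As $\dim A'\le r$, this gives a framed cycle $\Gamma_*Z$.

In this way $\sH$ and $F$ operate on framed cycles. The next two sections prove the following.

\begin{proposition}\label{key}
$H_b(F)_*Z=0$ for every framed cycle $Z$.
\end{proposition}

Let $\gamma$ denote the action of $\sigma^n$ on framed points, the framing being carried along by $\varphi^n$. Frobenius has degree $q^r$ on a variety of dimension $r$, so
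\begin{equation}\label{Fpush}
F_*Z=q^r\,\gamma Z .
\end{equation}

\section{Unramified isocrystals and toral points}\label{toral}

Take $b=p^\eta$, with the $\sigma$-average of $\eta$ \emph{antidominant}. Then $J$ is the group of points of an unramified reductive group, with Borel subgroups $T(\Q_p)N_J$ and $T(\Q_p)N_J^-$. Here $N_J=J\cap N(L)$ and $N_J^-=J\cap N^-(L)$. Fix an element $a\in p^\Lambda$ which is regular and antidominant.

Let $V$ be the Weyl module over $\Z_p$ of highest weight $2\rho$, with highest and lowest weight generators $w_+$ and $w_-$. Their lines define closed embeddings of $G/B$ and $G/B^-$ in the projective space of $V$.

\subsection{Components of $X_b$}
Let $S_\lambda$ and $S^-_\lambda$ be the orbits of $p^\lambda$ in $G(L)/G(W)$ under $N(L)$ and $N^-(L)$. The \emph{height} of $g\in S_\lambda$ is
\[
\hgt(g)=\langle2\rho,\lambda\rangle=\min\{e:p^ew_+\in gV_W\}.
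\]
The height of a framed point is that of its lattice. The closure of $S^-_\lambda$ is the union of the $S^-_{\lambda'}$ with $\lambda'\ge\lambda$. On this closure $\hgt\ge\langle2\rho,\lambda\rangle$, with equality only at $p^\lambda$; see \cite[\S2.2]{Zhu}.

By a \emph{component} of $X_b$ I mean an irreducible component of dimension $r$. A component $C$ is \emph{standard of weight $\lambda$} if $p^\lambda\in C\subset\overline{S^-_\lambda}$. Two facts from \cite[\S4.4]{XZ} are needed.
\begin{enumerate}
\item[(i)] If $X_b\cap S^-_\lambda$ is nonempty, it contains $p^\lambda$ and has dimension $r$. The group $N_J^-$ permutes its irreducible components transitively.
\item[(ii)] The stabilizer in $J$ of a component is hyperspecial \cite[Theorem 4.4.14]{XZ}; see also \cite[Theorem A]{HZZ}.
\end{enumerate}
For convenience I recall the reason for the transitivity. Put $b_\lambda=p^{\eta+\sigma\lambda-\lambda}$. The Lang map $u\mapsto(up^\lambda)^{-1}b\sigma(up^\lambda)$ is an $N_J^-$-torsor from $N^-(L)$ to $N^-(L)b_\lambda$. As $\mu$ is minuscule, the intersection of the target with $G(W)p^{\sigma\mu}G(W)$ is either empty or the irreducible set $N^-(W)b_\lambda N^-(W)$.

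By (i), every component is $J$-conjugate to a standard one. Translation by $T(\Q_p)$ preserves standard components. By (ii) and the Iwasawa decomposition, every component $C$ is therefore $uC_0$, with $u\in N_J$ and $C_0$ standard of some weight $\lambda$. The height on $C$ has its minimum at the single point $up^\lambda$. So $\lambda(C)=\lambda$ is well defined. By (i), components with the same $\lambda(C)$ are $J$-conjugate.

\begin{lemma}\label{extreme}
Let $\Sigma$ be a nonempty finite set of components. After translating $\Sigma$ by an element of $J$, there is a standard $C_1\in\Sigma$ such that every other $C\in\Sigma$ satisfies
\[
\langle2\rho,\lambda(C)\rangle\ge\langle2\rho,\lambda(C_1)\rangle\quad\text{and}\quad\lambda(C)\ne\lambda(C_1).
\]
\end{lemma}

\begin{proof}
By (ii) there is a $J$-equivariant map $C\mapsto o(C)$ to the hyperspecial points of the extended building of $J$, injective on each orbit. Take a hyperspecial origin in the apartment of $T$, with stabilizer $K_0$. Let $\ret$ be the $N_J$-invariant retraction to the apartment, with coordinates in which $p^\lambda$ translates by $\lambda$. Then $\lambda(C)-\ret o(C)$ is invariant under $N_JT(\Q_p)$, so it is constant on $J$-orbits.

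On the $K_0$-orbit of a hyperspecial point, the function $\langle2\rho,\ret(\cdot)\rangle$ attains its minimum exactly once, at a point of the apartment. This is \cite[4.4.4]{BT}, applied to the adjoint group.

Choose $\kappa\in K_0$ and $C_1\in\Sigma$ minimizing $\langle2\rho,\lambda(\kappa C_1)\rangle$, and replace $\Sigma$ by $\kappa\Sigma$. Suppose that $C\in\Sigma$ has $\lambda(C)=\lambda(C_1)$. Then $C$ and $C_1$ lie in one $J$-orbit, and $\ret o(C)=\ret o(C_1)$. By minimality both $o(C)$ and $o(C_1)$ lie in the apartment. Hence they are equal, and $C=C_1$. A further translation by $N_J$ makes $C_1$ standard and changes no $\lambda(C)$.
\end{proof}

\subsection{Lifts of toral points}
A framed point $x$ is \emph{toral of weight $\lambda$} if $\lat(x)=p^\lambda$. Then $\eta+\sigma\lambda-\lambda=\sigma\mu'$ for some $\mu'\in\Omega\mu$, called the \emph{type} of $x$. The aperture at $x$ is induced from a $(T,\mu')$-aperture.

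Deform this aperture with structure group $T$, $B$ or $B^-$. By formal \'etaleness and Grothendieck--Messing theory, we get closed formal subschemes $\fD_T(x)$, $\fD_B(x)$ and $\fD_{B^-}(x)$ of the completion of $\sS_W$ at $x$. They are formally smooth over $W$. The tangent space of each is spanned by the roots $\alpha$ of the group in question with $\langle\alpha,\mu'\rangle=-1$. Since $\langle\rho,\mu'\rangle=-\langle\rho,\nu_b\rangle$, their relative dimensions are $0$, $d-r$ and $r$. The last two are transversal.

Put $c=\langle2\rho,\eta\rangle$. This is the slope of the line $Lw_+$.

\begin{lemma}\label{borel}
\begin{enumerate}
\item Let $y$ be a classical point with framed reduction $x$, and $V_y$ its Galois lattice attached to $V$. Suppose that $p^ew_+$ corresponds under $D_{\mathrm{cris}}$ to a map $\Z_p(-c)\to V_y$. Then $\hgt(x)\le e$. If equality holds and $x$ is toral, then $y$ lies in $\fD_B(x)$.
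\item Let $Z$ be an irreducible framed variety such that $\lat(Z)$ is standard of weight $\lambda$. Let $x\in Z$ lie over $p^\lambda$. Then the completion of $Z$ at $x$ is $\fD_{B^-}(x)\otimes\kb$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $R$ be the ring of integers over which $y$ is defined. By \cite{BS}, the map extends to a map of prismatic $F$-crystals over $R$, from a Breuil--Kisin twist to the crystal attached to $V$. Specializing shows that $p^ew_+$ lies in the lattice of $x$. Thus $\hgt(x)\le e$.

The map is also one of $F$-gauges. Indeed, on a quasiregular semiperfectoid cover, the filtration of a vector bundle $F$-gauge $M$ is $\varphi^{-1}(I^\bullet M)$, as is seen in a filtered basis.

Suppose that equality holds and $x$ is toral. Then at $x$ the map is the inclusion of the highest weight summand. By Nakayama's lemma it is the inclusion of a line subbundle everywhere. This line satisfies the equations of $G/B$, because it does so on isocrystals. So it defines a reduction of the aperture to $B$, lifting the given one at $x$.

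(2) Consider an arc $\operatorname{Spec}\kb[[u]]\to Z$ centered at $x$. Its lattices lie in $S^-_\lambda$, since this orbit is open in its closure. So the constant vector $p^\lambda w_-$ is integral, as can be checked over the perfection. It defines a map of $F$-crystals over $R=\kb[[u]]$ which at $x$ is the inclusion of the lowest weight summand.

The ring $R$ is quasisyntomic, so the argument of (1) shows that the arc lies in $\fD_{B^-}(x)$. Such arcs are dense in the reduced formal germ of $Z$. This gives an inclusion, and both sides have dimension $r$.
\end{proof}

\subsection{The action of Frobenius}
For toral $x$, let $\xi_x\in\sS(W)$ be the point $\fD_T(x)$. Its Galois representation comes with a reduction to $T(\Z_p)$. So for $\tau\in T(\Q_p)$ the Hecke translate $\xi_x\tau\in\sS(W)$ is defined. Write $x\tau$ for its framed reduction.

The point $x\tau$ is toral of the same type, with lattice $\tau p^\lambda$. By full faithfulness of the \'etale realization \cite[\S1.5]{MY}, one has $\xi_{x\tau}=\xi_x\tau$. This defines an action of $\Lambda$ on toral points, and it commutes with $\gamma$.

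\begin{proposition}\label{recip}
Let $x$ be toral of type $\mu'$, and let $\fo$ be the orbit of $\mu'$, of length $m$. Then $\gamma^mx=x\,p^{\lambda_\fo}$.
\end{proposition}

For Hodge type this says that a power of Frobenius lifts to a $p$-divisible group with complex multiplication. In general a global input is needed, and $\xi_x$ is usually not a special point. The proof imitates Anosov's closing lemma. It finds periodic points through Hrushovski's theorem, as Fakhruddin \cite{Fa} did. That the lift is special at $\mu$-ordinary points was shown in \cite{BST,MY}.

\begin{proof}
Conjugating by $p^\lambda$, assume that $b=p^{\sigma\mu'}$ and $\lat(x)=1$. Let $E'$ be the unramified extension of $\Q_p$ of degree $nm$, and let $\Nm:E'^\times\to T(\Q_p)$ be the norm of $\mu'$. Put $\tau_0=\Nm(p)=p^{\lambda_\fo}$. Normalize the Artin map so that uniformizers go to arithmetic Frobenius elements.

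Push the aperture of the Lubin--Tate group of $(E',p)$ out along $\Nm^{-1}$. This gives a $(T,\mu')$-aperture $\cQ$ over $O_{E'}$, whose crystal has Frobenius $b\sigma$. On its \'etale realization $\Art(p)$ acts trivially, and $\Art(u)$ acts by $\Nm(u)$ for units $u$.

Let $\Ig$ be the perfect scheme of framed points with lattice $1$, that is, of isomorphisms of the aperture with the one induced from $\cQ$. A family of isocrystals of constant class $b$ is a pro-\'etale $J$-torsor \cite[Theorem I.2.1]{FS}. So $\Ig$ is a profinite \'etale torsor under $J\cap G(W)$ over the perfection of a central leaf. On $\Ig(\kb)$ consider the commuting bijections
\[
R_\tau(z)=\tau^{-1}(z\tau)\quad(\tau\in T(\Q_p)),\qquad\Phi(z)=\tau_0^{-1}\gamma^mz .
\]
We must show that the set $\mathcal B=\{z:\Phi z\ne R_{\tau_0}z\}$ is empty. It is stable under every $R_\tau$.

\smallskip
\emph{Step 1: a point with $R_a^ez\in T(\Z_p)z$ for some $e>0$ is not in $\mathcal B$.}
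Fix a trivialization of the \'etale realization of $\cQ$. It lifts each $\xi_z$ to a point $\tilde\xi_z\in Sh_\infty(\overline L)$, and $\tilde\xi_z$ determines $z$. Since $(b\sigma)^{nm}=\tau_0\sigma^{nm}$, the map $\Phi$ is the Galois action coming from the model of $\cQ$ over $O_{E'}$. Therefore
\[
\tilde\xi_{R_\tau z}=\tilde\xi_z\tau,\qquad\tilde\xi_{\Phi z}=\Art(p)\tilde\xi_z .
\]

By hypothesis $\tilde\xi_z$ is fixed by a regular element $a'\in a^eT(\Z_p)$. Embed $\overline L$ in $\mathbb C$ over $E$, and write $\tilde\xi_z=[h,g]$. There is then $\delta\in G(\Q)$ fixing $h$ such that $g_p^{-1}\delta g_p$ equals $a'$ modulo the center. The connected centralizer of $\delta$ is a maximal torus through which $h$ factors, and $g_p$ conjugates it to $T$. So $\tilde\xi_z$ is special.

Let $\mu''\in\Omega\mu$ correspond to the inverse of the Hodge cocharacter of $h$. By the reciprocity law of the canonical model, $\Art(u)$ acts on $\tilde\xi_z$ by the norm of $\mu''(u)$. Comparing the actions of inertia gives $\mu''=\mu'$. Hence $\Art(p)\tilde\xi_z=\tilde\xi_z\tau_0$, as required.

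\smallskip
\emph{Step 2: constructibility.}
Let $c_\tau(z)\in\sC_\tau(\kb)$ be the reduction of the point of $\sC_\tau$ defined by $\tilde\xi_z$. I claim that $c_\tau$ factors through $J'\backslash\Ig$ for a small open subgroup $J'$, and is a morphism on each stratum of a finite stratification.

Work on an affine open $\operatorname{Spec}A\subset\Ig$ lying over an affine open of $\sS$. By formal \'etaleness, the constant aperture $\cQ$ gives a $W(A)$-point of $\sS$. Its reduction to $T$ lifts this point to $\sC_\tau$ over $W(A)[1/p]$. Let $\sS'$ be the normalization of $\sS$ in the generic fiber of $\sC_\tau$, through $s$. Since $W(A)$ is integrally closed in $W(A)[1/p]$, we get a $W(A)$-point of $\sS'$.

The proper map $\sC_\tau\to\sS'$ is an isomorphism on generic fibers. So it is dominated by the blowup of an ideal containing some $p^i$. Modulo $p^{i+1}$, the generators of this ideal are Witt vectors defined at a finite level of $\Ig$. Stratify by their minimal valuation. On each stratum the ideal is generated by a power of $p$, so the point lifts to the blowup. Reducing modulo $p$ proves the claim, because $\sC_\tau$ is of finite type.

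By Lemma \ref{theta}, the framed point $z\tau$ is determined by $z$ and $c_\tau(z)$. It follows that $R_\tau$ is a morphism on each stratum, and that
\begin{equation}\label{equiv}
R_\tau(jz)=\tau^{-1}j\tau\,R_\tau(z)\qquad(j\in J').
\end{equation}
Also $z\notin\mathcal B$ if and only if $c_{\tau_0}(z)$ lies over the graph of $F^m$ and has $\theta=\varphi^{-nm}$. So $\mathcal B$ is the preimage of a constructible subset of $J'\backslash\Ig$, for $J'$ small.

\smallskip
\emph{Step 3: closed approximate orbits.}
Suppose that $\mathcal B\neq\emptyset$. Take any sufficiently small $J'$ and put $I=J'\backslash\Ig$. Let $\mathcal R\subset I\times I$ be the image of $\{(z,R_az):z\in\mathcal B\}$. By Step 2 it is constructible, with finite fibers over the first factor.

Let $z_0,z_1,\dots$ be the image in $I$ of a forward $R_a$-orbit in $\mathcal B$. For large $i_0$, the Zariski closures $I_0$ of $\{z_i\}_{i\ge i_0}$ and $I_1$ of $\{(z_i,z_{i+1})\}_{i\ge i_0}$ do not depend on $i_0$. Both projections $I_1\to I_0$ have dense image, and $\mathcal R$ contains a dense open subset of $I_1$.

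Each top-dimensional irreducible component of $I_0$ is dominated under the second projection by a component of $I_1$. The first projection is generically finite on that component, so it too dominates a top-dimensional component of $I_0$. Following these links, we eventually return to a component already met. So some irreducible family of $\mathcal R$-paths of fixed length dominates the same component at both ends.

Hrushovski's theorem \cite[Theorem 0.1]{Va} says that an irreducible correspondence which dominates an irreducible variety over $\kb$ under both projections meets the graph of every sufficiently large power of Frobenius. Take the Frobenius of a finite field over which $\mathcal R$ and these components are defined. We get an $\mathcal R$-path from a point to one of its Frobenius conjugates. The conjugates of this path join up to a closed path. Thus there are $z_i\in\mathcal B$ and $\kappa_i\in J'$, indexed by $i\in\Z/e$ for some $e>0$, with
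\[
R_az_i=\kappa_iz_{i+1}.
\]

\smallskip
\emph{Step 4: closing the orbit.}
We look for $j_i\in J'$ with
\begin{equation}\label{shadow}
a^{-1}j_ia\,\kappa_i\,j_{i+1}^{-1}\in T(\Z_p).
\end{equation}
Put $\mathfrak u=\operatorname{Lie}N_J\oplus\operatorname{Lie}N_J^-$. Choose a norm on $\operatorname{Lie}J$ adapted to the root decomposition, and take $J'$ to be the exponential of a small ball. Set $j_i=\exp u_i$ with $u_i\in\mathfrak u$. Taking logarithms and projecting to $\mathfrak u$, condition \eqref{shadow} reads
\[
\operatorname{Ad}(a^{-1})u_i-u_{i+1}=-\operatorname{pr}_{\mathfrak u}\log\kappa_i+(\text{terms of order at least }2).
\]
The operator $\operatorname{Ad}(a^{-1})$ strictly contracts one summand of $\mathfrak u$ and strictly expands the other. So the left side is an invertible operator on $\mathfrak u^e$, whose inverse has norm at most $1$. The bounds on the higher terms do not depend on $e$. Hence the contraction principle solves \eqref{shadow} once $J'$ is small enough, independently of $e$.

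By \eqref{equiv}, the points $z_i'=j_iz_i\in\mathcal B$ satisfy $R_az_i'\in T(\Z_p)z'_{i+1}$. This contradicts Step 1.
\end{proof}

\section{Congruence relation on one Newton stratum}\label{stratum}

\subsection{Ideas of the proof}
To each toral point $x$ I attach an analytic cycle $Y_x$ of codimension $r$. It is the stable manifold of $\xi_x$ under translation by $a$, and it defines a linear form on framed cycles. Proposition \ref{recip} will show that $H_b(F)$ kills these linear forms. Lemmas \ref{extreme} and \ref{borel} will show that the forms and their $J$-translates detect every framed cycle.

\subsection{Tubes and the pairing}
A framed variety $A$ is, \'etale locally, a closed subscheme of $\sS_W$. So the formal completion of $\sS_W$ along $A$ is defined. Let $\tube A$ be its generic fiber, as a Berkovich space. Inclusions of framed varieties give open immersions of tubes. Let $\cM$ be the union of all the tubes. Its classical points are the integral classical points of $Sh$ together with a framing of the reduction.

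The group $J$ acts on $\cM$, and so does $\gamma$, semilinearly. The Hecke correspondences lift to $\cM$, by Lemmas \ref{theta} and \ref{image} and because the completions are formally \'etale over $\sS_W$. The framing and the Hodge filtration define a period map
\[
\pi:\cM\longrightarrow\Fl
\]
to the variety of filtrations of type $\mu$. It is \'etale by Kodaira--Spencer, $J$-equivariant, and invariant under Hecke correspondences.

Since $\sS$ is smooth, Berkovich's comparison theorem \cite[Theorem 3.1]{Be} identifies the geometric cohomology of $\tube A$, with coefficients in $\Z/\ell^i$, with that of $A$. The same holds over any open subset of $A$. So a smooth closed subspace $Y\subset\cM$ of codimension $r$ has a class in $H^{2r}(A,\Z_\ell(r))$, compatibly with enlarging $A$. Evaluating this class on a framed cycle $Z$ gives a number $\langle Y,Z\rangle$.

For $f=1_{K_pgK_p}$ put $f^*Y=s_*t^*Y$, and extend linearly in $f$.

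\begin{lemma}\label{pairing}
\begin{enumerate}
\item $\langle Y,f_*Z\rangle=\langle f^*Y,Z\rangle$ and $\langle Y,F_*Z\rangle=q^r\langle\gamma^{-1}Y,Z\rangle$.
\item Let $Z$ be irreducible and smooth at $x$. Suppose that $Y\cap\tube Z$ is the generic fiber of a formally smooth closed formal subscheme $\fD$ of the completion of $\sS_W$ at $x$, transversal to $Z$. Then $\langle Y,Z\rangle=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The scheme $\sC_g$ is flat of relative dimension $d$, and $\sS$ is smooth. So the relative fundamental class of $\sC_g$ gives a map $Rs_*\Z/\ell^i\to\Z/\ell^i$ on $\sS_W$. On the generic fiber this is the trace of a finite \'etale map. On $A$ it is dual to $Z\mapsto Z\times_\sS[\sC_{g,k}]$, by the compatibility of cycle classes with refined intersection. The comparison between $A$ and $\tube A$ is functorial in complexes on $\sS_W$ and commutes with $t^*$. This gives the first formula. The second follows from \eqref{Fpush}, since $\gamma$ preserves the pairing by transport of structure.

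(2) By transversality, $\fD$ is closed in the completion along $Z$. On a neighborhood of $x$ it is cut out by $r$ functions, which restrict to \'etale coordinates on $Z$. They define a map to the formal affine space of dimension $r$. The class of $Y$, as a class with support in $x$, is the pullback of the class of the zero section. It is therefore the class of the point $x$ on $Z$.
\end{proof}

\subsection{The cycles $Y_x$}
Let $x$ be toral of weight $\lambda$ and type $\mu'$. Let $\Fl_{\mu'}$ be the $N$-orbit of the filtration defined by $\mu'$. It is an affine space of dimension $d/2-\langle\rho,\mu'\rangle=d-r$, with origin $\pi(\xi_x)$. The element $a$ expands each root coordinate on it. Put $\cY=\pi^{-1}(\Fl_{\mu'})$.

The space $\cY$ is smooth of codimension $r$, and it is closed in $\cM$. Indeed, on the cell $\Fl_{\mu''}$ the line $Lw_+$ has Hodge degree $\langle2\rho,\mu''\rangle$. On $\Fl_{\mu'}$ this equals the slope $c$. On a cell of smaller dimension it exceeds $c$, which weak admissibility forbids.

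By the relative crystalline comparison, $w_+$ defines over $\cY$ a map from $\Q_p(-c)$ to the local system attached to $V$. Its image gives a reduction of $Sh_\infty|_\cY$ to $B(\Z_p)$. Let $e(y)$ be the integer such that $p^{e(y)}w_+$ is primitive in the Galois lattice at $y$. The function $e$ is locally constant on $\cY$.

Hecke translates $yg$ of points of $\cY$ will be formed with trivializations adapted to this reduction. If $\tau\in T(\Q_p)$ is antidominant, then $\tau^{-1}B(\Z_p)\tau\subset K_p$. So $y\mapsto y\tau$ is a morphism $\cY\to\cY$ over $\Fl_{\mu'}$.

The generic fiber of $\fD_B(x)$ is a connected open subspace of $\cY$. Choose a polydisc $\Delta$ about the origin of $\Fl_{\mu'}$ over which $\pi$ has a section through $\xi_x$ inside this subspace. The toral point $a^{-i}(xa^i)$ also has weight $\lambda$. So it has the same deformation space and the same period map as $x$. Translating by $a^i\in J$, we get sections
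\[
\epsilon_i:a^i\Delta\longrightarrow\cY\cap\tube{xa^i}
\]
through $\xi_xa^i$. The polydiscs $a^i\Delta$ increase and exhaust $\Fl_{\mu'}$. A section of a separated \'etale map over a connected base is determined by one point. Hence $\epsilon_i(\cdot)a=\epsilon_{i+1}$ on $a^i\Delta$. Define
\[
Y_x=\{y\in\cY:ya^i=\epsilon_i(\pi(y))\text{ for all large }i\}.
\]
For each $i$ the condition is open and closed over $a^i\Delta$, and it implies the condition for $i+1$. So $Y_x$ is a union of connected components of $\cY$. It contains $\xi_x$ and does not depend on $\Delta$.

\begin{lemma}\label{Y}
\begin{enumerate}
\item $\gamma Y_x=Y_{\gamma x}$.
\item For $y\in\cY$, $u\in N(\Q_p)$ and $\tau\in T(\Q_p)$, one has $yu\tau\in Y_{x\tau}$ if and only if $y\in Y_x$.
\item Suppose that $Y_x$ meets the tube of a framed point $x'$. Then $\hgt(x')\le\hgt(x)$.
\item In (3), suppose that equality holds and that $x'=ux''$, with $u\in N_J$ and $x''$ toral. Then $x''$ has weight $\lambda$. If $x'$ itself is toral, then $x'=x$.
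\item $Y_x\cap\tube x$ is the generic fiber of $\fD_B(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is transport of structure.

(2) For large $i$, the element $\tau a^i$ is antidominant and $(\tau a^i)^{-1}u\tau a^i\in K_p$. So $yu\tau a^i=y\tau a^i$. By uniqueness of sections, translation by an antidominant element carries the sections for a toral point to the sections for its translate. Apply this to $\tau a^i$ and to $\tau^{-1}a^i$ to get the two implications.

(3) One has $e(ya)=e(y)+\hgt(a)$. On the connected image of $\epsilon_i$, the function $e$ equals $e(\xi_xa^i)=\hgt(x)+i\hgt(a)$. So $e=\hgt(x)$ on $Y_x$. Now use Lemma \ref{borel}(1).

(4) and (5). The element $u$ preserves $w_+$, $\cY$, $e$ and the height. By Lemma \ref{borel}(1), any classical point of $Y_x\cap\tube{x'}$ lies in the generic fiber of $u\fD_B(x'')$. This is connected and lies over a single cell, so it is contained in $Y_x$. For $x'=x$ this proves (5).

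In general it shows that $u\xi_{x''}\in Y_x$. Reducing the defining equation of $Y_x$ gives $u(x''a^i)=xa^i$ for large $i$. Comparing lattices shows that $x''$ has weight $\lambda$. If $x'$ is toral we may take $u=1$, and then $x'=x$.
\end{proof}

\begin{lemma}\label{triangular}
Let $x$ be toral of weight $\lambda$. Let $Z$ be an irreducible framed variety of dimension $r$, and put $\lambda'=\lambda(\lat Z)$.
\begin{enumerate}
\item If $\langle2\rho,\lambda'\rangle\ge\langle2\rho,\lambda\rangle$ and $\lambda'\ne\lambda$, then $\langle Y_x,Z\rangle=0$.
\item If $\lat Z$ is standard of weight $\lambda$, then $\langle Y_x,Z\rangle$ is $1$ for $x\in Z$ and $0$ for $x\notin Z$. At most one such $Z$ contains $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x'\in Z$ be the reduction of a classical point of $Y_x\cap\tube Z$. In both cases, Lemma \ref{Y}(3) gives
\[
\hgt(x')\le\langle2\rho,\lambda\rangle\le\langle2\rho,\lambda'\rangle\le\hgt(x').
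\]
So $\lat(x')$ is the point $up^{\lambda'}$ of minimal height on $\lat Z$. By Lemma \ref{Y}(4), this is impossible in case (1), and it forces $x'=x$ in case (2).

If $Y_x$ meets the tube of an open subset of $Z$, it does so in a classical point. Hence $Y_x\cap\tube Z$ is empty, unless we are in case (2) with $x\in Z$. In that case it is the generic fiber of $\fD_B(x)$, and the germ of $Z$ at $x$ is $\fD_{B^-}(x)\otimes\kb$ by Lemma \ref{borel}(2). This germ determines $Z$, and Lemma \ref{pairing}(2) gives the value $1$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}\label{keyproof}
Consider the vector space with a basis $[x]$ indexed by the toral points. Make it a module over $\Ql[\Lambda][X]$ by
\[
e^\lambda[x]=p^{\langle\rho,\lambda\rangle}[xp^{-\lambda}],\qquad X[x]=q^r[\gamma^{-1}x].
\]
Pair it with framed cycles through $[x]\mapsto Y_x$.

The multiplicity of $f^*Y_x$ at $y$ is the sum of the $f(g)$ over those $g\in G(\Q_p)/K_p$ with $yg\in Y_x$. By the Iwasawa decomposition, Lemma \ref{Y}(2) and \eqref{satake}, the cycle $f^*Y_x$ is thus the one attached to $\mathcal S(f)[x]$. Lemmas \ref{pairing}(1) and \ref{Y}(1) now give
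\begin{equation}\label{adjoint}
\langle[x],P(F)_*Z\rangle=\langle\mathcal S(P)[x],Z\rangle\qquad\text{for all }P\in\sH[X].
\end{equation}

Let the type of $x$ lie in the orbit $\fo$, of length $m$. Then $\langle\rho,\lambda_\fo\rangle=-nm\langle\rho,\nu_b\rangle=nm(r-d/2)$. By Proposition \ref{recip},
\begin{equation}\label{kill}
X^m[x]=q^{mr}[xp^{-\lambda_\fo}]=q^{md/2}e^{\lambda_\fo}[x].
\end{equation}
So $P_\fo$ kills $[x]$. Since $b(\fo)$ is the class of $b$, so does $\mathcal S(H_b)$.

It follows that $Z'=H_b(F)_*Z$ pairs to zero with every $Y_x$. The action of $J$ commutes with $H_b(F)_*$, so the same holds for every $J$-translate of $Z'$.

Suppose that $Z'=\sum c_iZ_i\neq0$, with the $Z_i$ distinct and all $c_i\ne0$. Apply Lemma \ref{extreme} to the set of components $\lat(Z_i)$. After translating and renumbering, $\lat(Z_1)$ is the standard component given by that lemma, of weight $\lambda$ say. Choose $x\in Z_1$ over $p^\lambda$. Lemma \ref{triangular} gives $\langle Y_x,Z'\rangle=c_1\neq0$. This is a contradiction. \qed

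\section{Proof of the conjecture}\label{end}

\subsection{Proof of Theorem \ref{main}}
The induction over Newton strata follows Lee \cite{Lee}. Work in either of the two algebras of \S\ref{algebras}. Number $B(G,\mu)$ as $b_1,\dots,b_l$ so that each $U_i=\sS^{b_1}\cup\dots\cup\sS^{b_i}$ is open. Put
\[
\Gamma_0=1,\qquad\Gamma_i=H_{b_i}(F)\circ\Gamma_{i-1},
\]
where $\Gamma_{i-1}$ is applied first. I claim that $\Gamma_i$ vanishes on $s^{-1}(U_i)$.

Assume this for $i-1$, and write $b=b_i$. Over $U_i$, both $\Gamma_{i-1}$ and $\Gamma_i$ are then supported over $\sS^b$. If $b$ is not unramified, Proposition \ref{dim} finishes the step. If $b$ is unramified, each of their components over $U_i$ dominates a component of $\sS^b$ of dimension $d-r$.

Let $x$ be a general closed point of such a component of $\sS^b$, and choose a framing of $x$. Write $\Gamma_x$ for the Gysin fiber of a cycle $\Gamma$ at $x$. For general $x$, distinct prime cycles have nonzero effective fibers of dimension $r$ with no common component. So it suffices to show that $(\Gamma_i)_x=0$.

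In the case of $\Isog_k$, the cycle $(\Gamma_{i-1})_x$ is itself a framed cycle $Z$, because a quasi-isogeny is determined by its effect on isocrystals. In the case of $\sS_k\times\sS_k$, it is the pushforward to $\sS_{\kb}$ of a framed cycle $Z$, by Lemma \ref{image}. Gysin maps commute with each other and with proper pushforward \cite[Chapter 6]{Fu}. Hence $(\Gamma_i)_x$ is $H_b(F)_*Z$, or its pushforward. This is zero by Proposition \ref{key}, and the claim follows.

By \eqref{factor}, $\Hred(F)=\Gamma_l=0$. Since $\Hred$ divides $H$, also $H(F)=0$. \qed

\subsection{Proof of Theorem \ref{sharp}}
Suppose that $P(F)=0$ in $\Q[\Isog_k]$. The operations of \S\ref{action} depend only on the cycle in $\Isog_k$, so $P(F)_*$ kills all framed cycles. We must show that each $P_\fo$ divides $\mathcal S(P)$. By $\Omega^\sigma$-invariance, we may assume that the elements $\mu'\in\fo$ have antidominant average. Take $b=p^{\sigma\mu'}$.

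The stratum $\sS^b$ is nonempty \cite[\S1.4]{MY}. By Rapoport--Zink uniformization \cite{HP,Kim}, each framed point lies on a copy of the reduced Rapoport--Zink space. That space carries a framing, has perfection $X_b$, and has projective irreducible components. So there is a toral point $x$ of type $\mu'$. Moreover, by fact (i) of Section \ref{toral}, every toral point lies on a framed variety which maps onto a standard component of the same weight.

The points $\gamma^{-i}xp^{-\lambda}$, for $0\le i<m$ and $\lambda\in\Lambda$, have distinct weights. Indeed, different $i$ give different types, and $G=G^c$. Pair their cycles $Y$ with the framed varieties just found. By Lemma \ref{triangular} the resulting matrix is unitriangular when ordered by height. So these points define linearly independent forms on framed cycles.

By \eqref{kill}, the annihilator of the form $\langle Y_x,\cdot\rangle$ in $\Ql[\Lambda][X]$ is therefore exactly $(P_\fo)$. By \eqref{adjoint} it contains $\mathcal S(P)$. Thus $\Hred$ divides $P$. The converse is Theorem \ref{main}. \qed

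\subsection{Proof of Corollary \ref{coh}}
Spread out $Sh$ together with a smooth compactification whose boundary is a normal crossings divisor. For almost all $v$, the result is an integral canonical model \cite[\S1.1]{MY} with a smooth compactification by a relative normal crossings divisor. Specialization then identifies $H_c^\bullet$ and $H^\bullet$ of the geometric generic fiber with those of $\sS_{\kb}$, for every $\ell\ne p$.

The cycles of \S\ref{algebras} are proper over both factors, so they act on these groups by $s_*t^*$. The cycle $F$ acts as the geometric Frobenius. The specialized Hecke cycles act as the Hecke operators, by the trace map used in Lemma \ref{pairing}. The corollary now follows from Theorem \ref{main}. \qed

\end{document}
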